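\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\AS}{\mathbb{A}^S}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hGamma}{\widehat{\Gamma}}
\newcommand{\hOmega}{\widehat{\Omega}}
\newcommand{\Gis}{G_{\mathrm{is}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
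\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[Representation growth and congruence subgroups]{Representation growth detects the congruence subgroup property in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lubotzky and Martin showed that an $S$-arithmetic group with the congruence subgroup property has polynomial representation growth. They proved the converse over number fields and conjectured it over global function fields. We prove their conjecture, under the customary Margulis--Platonov hypothesis on normal subgroups of the group of rational points. More precisely, if the congruence kernel is infinite, then there are at least $n^{c\log n}$ irreducible representations of degree at most $n$ for all large $n$. If the congruence kernel has an infinite prosoluble quotient, then both the representation growth and the subgroup growth are at least $\exp(n^{\varepsilon})$.

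The main step is local. A non-trivial smooth representation of an isotropic, simply connected simple group over a local field grows exponentially, even when the local field and the coefficient field have the same positive characteristic.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The congruence subgroup property is defined in arithmetic terms, but over number fields it can be read off from the abstract group. Platonov and Rapinchuk \cite{PlR} and Lubotzky \cite{Lu} characterised it by bounded generation of the profinite completion, and Lubotzky \cite{Lu} characterised it by subgroup growth. Over function fields the congruence completion itself fails both criteria (see \cite{LS}), so a different invariant is needed.

A candidate was proposed by Lubotzky and Martin \cite{LM}. For a profinite group $P$ and a discrete field $E$, let $R(P,E,n)$ be the number of isomorphism classes of continuous irreducible representations of $P$ over $E$ of dimension at most $n$; this number may be infinite. One says that $P$ has \emph{polynomial representation growth} (PRG) if $R(P,\CC,n)$ is bounded by a polynomial in $n$. Lubotzky and Martin proved that the congruence subgroup property implies PRG, apart from some cases in characteristic $2$ which were settled by Garc\'ia-Rodr\'iguez \cite{GR}. They proved the converse in characteristic zero. In positive characteristic they obtained partial results and conjectured that the converse still holds. The purpose of this article is to prove that conjecture.

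Our final counting argument resembles one which Corob Cook, Kionke and Vannacci \cite{CKV} use for representation growth over finite fields. A growth condition fails once a chief factor occurs in a quotient to a power that is large compared with the size of the representations it produces \cite[Theorem A(ii)]{CKV}. Moreover, counts of irreducible modules can be moved between a group and its open subgroups at a controlled cost \cite[Section 4]{CKV}. That an infinite congruence kernel involves an infinite power of a finite simple group goes back to Rapinchuk (see \cite{PlR} and \cite[Chapter 7]{LS}), and this fact underlies the results over number fields. Our task is to show that a large part of this power is already visible in a subgroup of small index.

The difficult case is that of a cyclic group of order $p$, where $p$ is the characteristic of the global field. To see why, let $F=\F_p(\!(t)\!)$ and $\fo=\F_p[\![t]\!]$. The group $\SL_2(\fo)$ acts faithfully on $(F/\fo)^2$, but its $n$-th congruence subgroup fixes only $p^{2n}$ vectors. This is polynomial in the index, so a module of this kind in the dual of the congruence kernel would not contradict PRG. We exclude such modules by using the action of the non-compact group $\SL_2(F)$.

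\subsection*{Main results}

Throughout, $k$ is a global field and $G\le \SL_d$ is a connected, simply connected, absolutely almost simple $k$-group. We fix a finite set $S$ of places, containing the archimedean ones, such that $\prod_{v\in S}G(k_v)$ is not compact and $G$ is isotropic at every non-archimedean place in $S$. Let $\cO_S$ be the ring of $S$-integers. Put $\Gamma=G(k)\cap\SL_d(\cO_S)$, and write $\Gamma(\fa)$ for the principal congruence subgroup of level $\fa$. The \emph{congruence kernel} $C$ is the kernel of the map from the profinite completion $\hGamma$ onto the congruence completion. We say that $\Gamma$ has the \emph{congruence subgroup property} (CSP) if $C$ is finite.

As in the earlier characterisations, we assume that the normal subgroups of $G(k)$ have the form predicted by Margulis and Platonov. This condition, denoted (MP), is recalled in Section~\ref{sec:kernel}. It is known, for instance, for isotropic groups and for inner forms of type $\mathsf A$ (see \cite{PR10}). A proof for all groups over global function fields has been announced in \cite{OAI}. We do not use that preprint; granting it, (MP) may be deleted from all our statements in positive characteristic.

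\begin{introthm}\label{thm:main}
Assume {\rm(MP)}. If $\Gamma$ does not have the CSP, then there is $c>0$ such that
\[
R(\hGamma,\CC,n)\ge n^{c\log n}
\]
for all sufficiently large $n$. The same bound holds over every algebraically closed field, with the possible exception of one positive characteristic. In particular, if $\hGamma$ has PRG, then $\Gamma$ has the CSP.
\end{introthm}

For function fields the last assertion is the conjecture of Lubotzky and Martin; note that only representations with finite image need to be counted. For number fields it is their theorem, and we include that case because the proof is the same. The result is of most interest for anisotropic groups of type $\mathsf A$ and of $S$-rank at least two, such as norm one groups of division algebras. For these the congruence subgroup problem is, to our knowledge, still open.

Theorem~\ref{thm:main} is deduced from a structural statement.

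\begin{introthm}\label{thm:powers}
Assume {\rm(MP)} and suppose that $C$ is infinite. Then there are a finite simple group $T$, a normal subgroup $\Delta$ of finite index in $\Gamma$, a maximal ideal $\fp$ of $\cO_S$ and an integer $f\ge1$ such that
\[
\Delta\cap\Gamma(\fp^{fj})\quad\text{maps onto}\quad T^{2^j}
\]
for every $j\ge1$. If $C$ has an infinite prosoluble quotient, then $T$ can be chosen of prime order.
\end{introthm}

This gives a criterion in terms of powers of simple groups, comparable to the conditions on crown-based powers in \cite{CKV}.

\begin{introcor}\label{cor:equivalence}
Assume {\rm(MP)}. The following are equivalent:
\begin{enumerate}[(i)]
\item $\Gamma$ has the CSP;
\item $\hGamma$ has PRG;
\item for every finite simple group $T$ there is a constant $b$ such that, if a normal subgroup of finite index $h\ge2$ in $\Gamma$ maps onto $T^m$, then $m\le b\log h$.
\end{enumerate}
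\end{introcor}

When $T$ is abelian, the lower bound is much stronger and applies to subgroup growth as well.

\begin{introcor}\label{cor:soluble}
Assume {\rm(MP)} and suppose that $C$ has an infinite prosoluble quotient. Then there is $\varepsilon>0$ such that, for all sufficiently large $n$, we have $R(\hGamma,\CC,n)\ge\exp(n^\varepsilon)$ and $\Gamma$ has at least $\exp(n^\varepsilon)$ subgroups of index at most $n$.
\end{introcor}

All of these results rest on the following local theorem. It needs no admissibility assumption and no restriction on either characteristic.

\begin{introthm}\label{thm:local}
Let $F$ be a non-archimedean local field and let $\mathcal G$ be a connected, simply connected, absolutely almost simple $F$-group which is isotropic over $F$. Let $V$ be a smooth representation of $\mathcal G(F)$ over an arbitrary field, and let $x\in V$ be a vector which is not fixed by $\mathcal G(F)$. Then there is a compact set $\Omega\subseteq\mathcal G(F)$, containing $1$, such that
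\[
\dim\spn(\Omega^n x)\ge 2^n\qquad\text{for all }n\ge1.
\]
\end{introthm}

\subsection*{Organisation of the article}
Section~\ref{sec:prelim} fixes the notation and states the results that we quote. Theorem~\ref{thm:local} is proved in Section~\ref{sec:local}. In Section~\ref{sec:structure} we split off the central part of the congruence kernel, and in Section~\ref{sec:powers} we apply the local theorem to the remaining part to obtain Theorem~\ref{thm:powers}. Section~\ref{sec:counting} contains the counting arguments which give Theorem~\ref{thm:main} and the two corollaries.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Notation}
Homomorphisms and quotients of topological groups are understood to be continuous. For subgroups $A$ and $B$ of a topological group, $[A,B]$ is the abstract commutator subgroup and $\overline{[A,B]}$ is its closure. If $\Omega$ is a subset of a group, then $\Omega^n$ is the set of products of $n$ elements of $\Omega$. For a finite simple group $T$, which may be abelian, $T^m$ denotes the direct power.

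An action on a set or on a vector space is \emph{smooth} if every point has an open stabiliser. In a smooth representation, the translates of a vector by a compact set span a finite-dimensional subspace. We write $V^L$ for the space of $L$-fixed vectors in $V$, and $E[L]$ for the abstract group algebra.

\subsection{Isotropic groups over local fields}

\begin{thm}\label{thm:localfacts}
Let $F$ and $\mathcal G$ be as in Theorem~\ref{thm:local}.
\begin{enumerate}[(i)]
\item Every proper normal subgroup of $\mathcal G(F)$ lies in the finite centre of $\mathcal G$.
\item There is an $F$-homomorphism $\SL_2\to\mathcal G$ with finite kernel.
\end{enumerate}
\end{thm}

Part (i) combines Tits' simplicity theorem with the solution of the Kneser--Tits problem over local fields; see \cite[Chapter I, \S1.5 and \S2.3]{Ma}. Part (ii) follows from \cite[Th\'eor\`eme 7.2]{BT}. In particular, $\mathcal G(F)$ is perfect and has no proper subgroup of finite index.

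\subsection{The congruence kernel}\label{sec:kernel}
Our reference for this subsection is \cite{PR10}. Let $\AS$ be the restricted product of the fields $k_v$ with $v\notin S$. Let $\hG$ be the completion of $G(k)$ in the topology defined by the finite index subgroups of $\Gamma$. This is a totally disconnected, locally compact group. It contains $G(k)$ as a dense subgroup and $\hGamma$ as a compact open subgroup. By strong approximation (see \cite{Pr} for function fields) there is an exact sequence
\[
1\longrightarrow C\longrightarrow \hG\stackrel{\pi}{\longrightarrow} G(\AS)\longrightarrow1,
\]
in which $\pi$ is open and restricts to the diagonal embedding on $G(k)$. Since $C$ is compact, preimages under $\pi$ of compact sets are compact.

For a non-zero ideal $\fa$ of $\cO_S$, let $J(\fa)$ be the group of elements of $G(\AS)$ which are integral and congruent to $1$ modulo $\fa$ at every place outside $S$. These groups form a neighbourhood basis of $1$. We put $\hGamma(\fa)=\pi^{-1}(J(\fa))$. This is an open normal subgroup of $\hGamma$ which meets $\Gamma$ in $\Gamma(\fa)$, and
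\begin{equation}\label{eq:index}
|\hGamma:\hGamma(\fa)|=|\Gamma:\Gamma(\fa)|\le|\cO_S/\fa|^{d^2}.
\end{equation}

Let $\cA$ be the set of non-archimedean places at which $G$ is anisotropic. It is finite and, by assumption, disjoint from $S$. Hence
\[
G(\AS)=G_\cA\times\Gis ,
\]
where $G_\cA=\prod_{v\in\cA}G(k_v)$ is profinite and $\Gis$ is the restricted product of the groups $G(k_v)$ with $v\notin S\cup\cA$. These factors generate a dense subgroup of $\Gis$. By Theorem~\ref{thm:localfacts}, the group $\Gis$ has dense commutator subgroup and no proper open subgroup of finite index.

The Margulis--Platonov condition is the following statement.
\begin{enumerate}
\item[(MP)] Every non-central normal subgroup of $G(k)$ is the preimage of an open normal subgroup of $G_\cA$ under the diagonal map.
\end{enumerate}

The \emph{metaplectic kernel} $M(S,G)$ is the group of classes of topological central extensions of $G(\AS)$ by $\mathbb R/\Z$ which split over the abstract group $G(k)$. We need only the following part of its computation by Prasad and Rapinchuk.

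\begin{thm}[\cite{PR96}]\label{thm:metaplectic}
The group $M(S,G)$ is finite.
\end{thm}

\section{Growth of smooth representations}\label{sec:local}

In this section $F$ is a non-archimedean local field with valuation ring $\fo$, uniformiser $\varpi$ and residue field of order $q$, a power of the prime $p$. We first treat the perfect group $L=\SL_2(F)$. Write
\[
u(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad
u^-(b)=\begin{pmatrix}1&0\\b&1\end{pmatrix},\qquad
h(s)=\begin{pmatrix}s&0\\0&s^{-1}\end{pmatrix},
\]
and $a=h(\varpi^{-1})$. For $i\in\Z$ define
\[
U_i=u(\varpi^{-2i}\fo),\qquad U_i^-=u^-(\varpi^{2i+1}\fo),\qquad Q=h(1+\varpi\fo).
\]
Then $aU_ia^{-1}=U_{i+1}\supseteq U_i$ and $aU_i^-a^{-1}=U_{i+1}^-\subseteq U_i^-$. Let $P_0$ be the group of matrices in $\SL_2(\fo)$ which are upper unitriangular modulo $\varpi$. It is an open pro-$p$ subgroup of $L$, and $P_0=U_0QU_0^-$. We put
\[
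P_i=a^iP_0a^{-i}=U_iQU_i^-.
\]

\begin{lem}\label{lem:generation}
For every $i$, the subgroups $P_i$ and $P_{i+1}$ generate $L$.
\end{lem}
\begin{proof}
We may take $i=0$. The group generated contains $U_1$ and $U_0^-$. It therefore contains $w(b)=u(b)u^-(-b^{-1})u(b)$ for $b=\varpi^{-1}$ and $b=\varpi^{-2}$, and hence also $w(\varpi^{-2})w(\varpi^{-1})^{-1}=a$. Conjugating by powers of $a$, we see that it contains $u(F)$ and $u^-(F)$. These two subgroups generate $L$.
\end{proof}

\subsection{Coefficients of characteristic \texorpdfstring{$p$}{p}}
We construct a sequence of vectors fixed by $P_0,P_1,P_2,\dots$, each obtained from its predecessor by an element of the commutative algebra $E[u(F)]$. Sequences of this kind were used by Pa\v{s}k\=unas \cite{Pa} to study the restriction of representations of $\GL_2(F)$ to a Borel subgroup. The point here is that every step doubles a dimension.

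\begin{prop}\label{prop:modular}
Let $V$ be a smooth representation of $L$ over a field $E$ of characteristic $p$, and let $x\in V\setminus V^L$. Then $\dim\spn(U_nP_0x)\ge2^n$ for all $n\ge0$.
\end{prop}
\begin{proof}
If $y\in V$ is fixed by $L$ modulo $V^L$, then $g\mapsto gy-y$ is a homomorphism $L\to V^L$, and this is trivial because $L$ is perfect. Replacing $V$ by $V/V^L$, we may therefore assume that $V^L=0$ and $x\ne0$.

Every non-zero smooth representation of a pro-$p$ group over $E$ has a non-zero fixed vector. Choose a non-zero $P_0$-fixed vector $y_0\in E[P_0]x$. We claim that there are non-zero vectors $y_i\in V^{P_i}$ and elements $\xi_i\in E[U_{i+1}]$ such that
\begin{equation}\label{eq:chain}
\xi_iy_i=y_{i+1}\qquad\text{and}\qquad \xi_iy_{i+1}=0\qquad\text{for all }i\ge0.
\end{equation}

Suppose that $y_i$ has been found. It is fixed by $QU_{i+1}^-\subseteq P_i$, so
\[
Y:=E[P_{i+1}]y_i=E[U_{i+1}]y_i.
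\]
Choose a non-zero vector $y_{i+1}\in Y^{P_{i+1}}$ and write $y_{i+1}=\xi_iy_i$ with $\xi_i\in E[U_{i+1}]$. As $U_{i+1}$ is abelian and $U_i$ fixes $y_i$, the group $U_{i+1}$ acts on $Y$ through the finite $p$-group $U_{i+1}/U_i$. The algebra $E[U_{i+1}/U_i]$ is local. If $\xi_i$ had non-zero augmentation, its image in this algebra would be a unit, and so
\[
y_i\in E[U_{i+1}]y_{i+1}=Ey_{i+1}.
\]
Then $y_i$ would be fixed by both $P_i$ and $P_{i+1}$, hence by $L$ (Lemma~\ref{lem:generation}), which is impossible. Thus $\xi_i$ has augmentation zero, and it kills the $U_{i+1}$-fixed vector $y_{i+1}$. This proves the claim.

Now fix $n$ and put $M_i=E[U_n]y_i$ for $0\le i\le n$. These spaces are non-zero and finite-dimensional. For $i<n$ the element $\xi_i$ lies in the commutative algebra $E[U_n]$, so it acts on $M_i$, and \eqref{eq:chain} gives
\[
\xi_iM_i=M_{i+1}\qquad\text{and}\qquad \xi_iM_{i+1}=0.
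\]
Hence $M_{i+1}$ is the image of an endomorphism of $M_i$ and is contained in the kernel of that endomorphism. It follows that $\dim M_i\ge2\dim M_{i+1}$, and so $\dim M_0\ge2^n$. Finally, $M_0\subseteq\spn(U_nP_0x)$.
\end{proof}

\subsection{Other coefficients}
In the remaining characteristics we use the standard argument with torus orbits of characters of a unipotent group.

\begin{prop}\label{prop:ordinary}
Let $V$ be a smooth representation of $L$ over a field $E$ of characteristic different from $p$, and let $x\in V\setminus V^L$. Then there are $g\in L$ and $n_0\ge0$ such that $\dim\spn(U_{n+n_0}gx)\ge2^n$ for all $n\ge0$.
\end{prop}
\begin{proof}
We may assume that $E$ is algebraically closed. The conjugates of $u(F)$ generate $L$, so there are $g\in L$ and $r\ge0$ such that $y=gx$ is not fixed by $U_r$. Choose $m\ge1$ such that $h(1+\varpi^m\fo)$ fixes $y$, and let $i\ge r+m$.

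The abelian pro-$p$ group $U_i$ acts diagonalisably on $Y=E[U_i]y$, and one of the characters which occur, say $\psi$, is non-trivial on $U_r$. The group $h(1+\varpi^m\fo)$ preserves $Y$ and permutes the characters which occur. So $\dim Y$ is at least the size of the orbit of $\psi$.

Regard $\psi$ as a character of $\varpi^{-2i}\fo$. If $h(s)$ fixes $\psi$, then $\psi$ is trivial on $(s^2-1)\varpi^{-2i}\fo$. This $\fo$-module cannot contain $\varpi^{-2r}\fo$, so $s^2-1\in\varpi^{2(i-r)}\fo$. Hence $s\equiv\pm1\pmod{\varpi^{i-r}}$. The orbit of $\psi$ therefore has at least $\frac12q^{i-r-m}$ elements, and we can take $n_0=r+m+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Theorem~\ref{thm:localfacts} there is a homomorphism $\iota\colon L\to\mathcal G(F)$ with infinite image, and the conjugates of $\iota(L)$ generate $\mathcal G(F)$. After conjugating $\iota$, we may assume that $\iota(L)$ does not fix $x$. Regard $V$ as a smooth representation of $L$. By Propositions~\ref{prop:modular} and~\ref{prop:ordinary}, there are $g\in L$ and $n_0\ge0$ such that
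\[
\dim\spn(U_{n+n_0}P_0gx)\ge2^n\qquad\text{for all }n\ge 0.
\]
Let $\Sigma=P_0\cup\{a,a^{-1},g\}$. Since $U_i=a^iU_0a^{-i}$, for $n\ge1$ we have
\[
U_{n+n_0}P_0g\subseteq\Sigma^{2(n+n_0)+3}\subseteq\Sigma^{(2n_0+5)n}.
\]
So $\Omega=\iota(\Sigma^{2n_0+5})$ has the required property.
\end{proof}

\section{The non-central part of the congruence kernel}\label{sec:structure}

From now on we assume (MP). The arguments of this section are of a familiar kind (compare \cite{PlR} and \cite[Chapter 7]{LS}). We give proofs because we need to know that it is the \emph{isotropic} places which act non-trivially. Define
\[
H=\pi^{-1}(\Gis),\qquad X=\pi^{-1}(G_\cA),\qquad C_0=\overline{[C,H]}.
\]
These are closed normal subgroups of $\hG$. The group $X$ is profinite, $\hG=HX$, and $[X,H]\le X\cap H=C$.

\begin{lem}\label{lem:H}
The group $H$ has no proper open subgroup of finite index, and $\overline{[H,H]}=H$.
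\end{lem}
\begin{proof}
We first show that every homomorphism from $\hG$ to a profinite group is trivial on $H$. Let $N$ be an open normal subgroup of finite index in $\hG$. Then $N\cap G(k)$ is infinite, hence non-central. By (MP) it equals $N'\cap G(k)$, where $N'\supseteq H$ is the preimage in $\hG$ of an open normal subgroup of $\hG/H=G_\cA$. Both $N$ and $N'$ are open and closed, and $G(k)$ is dense. So $N=N'\supseteq H$, as required.

Now let $H'$ be an open normal subgroup of finite index in $H$. The group $H'\cap C$ is open in $C$, so it contains $C\cap X_0$ for some open normal subgroup $X_0$ of $X$. As $H'\cap C$ is normal in $H$ and $\hG=HX$, the core $C'$ of $H'\cap C$ in $\hG$ still contains $C\cap X_0$. Thus $|C:C'|$ is finite.

Every open subgroup of finite index in $H$ maps onto $\Gis$. If it also contains $C'$, its index is therefore at most $|C:C'|$. Hence there is a smallest open subgroup $H_1$ of finite index in $H$ containing $C'$. It is normal in $\hG$ and contained in $H'$. The group $\hG/H_1$ has a finite normal subgroup with quotient $G_\cA$, so it is profinite. By the first paragraph $H_1=H$, and so $H'=H$. This proves the first assertion.

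The subgroup $C\,\overline{[H,H]}$ is closed, because $C$ is compact. It equals $H$, because $\Gis$ has dense commutator subgroup. Hence $H/\overline{[H,H]}$ is a quotient of the profinite group $C$, and it is trivial by the first assertion.
\end{proof}

\begin{prop}\label{prop:C0}
The group $C/C_0$ is finite and central in $\hG/C_0$, and $\overline{[C_0,H]}=C_0$.
\end{prop}
\begin{proof}
Let $Y$ and $N$ be closed normal subgroups of $\hG$ with $[[Y,H],H]\le N$. The three subgroup lemma gives $[Y,[H,H]]\le N$, and so $[Y,H]\le N$ by Lemma~\ref{lem:H}.

Taking $Y=C$ and $N=\overline{[C_0,H]}$, we obtain $\overline{[C_0,H]}=C_0$. Taking $Y=X$ and $N=C_0$, we obtain $[X,C]\le[X,H]\le C_0$. Since $\hG=HX$, the group $C/C_0$ is central in $\hG/C_0$.

Thus $\hG/C_0$ is a central extension of $G(\AS)$ which splits over $G(k)$. Pushing it out along characters of $C/C_0$ defines a homomorphism
\[
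\Hom(C/C_0,\mathbb R/\Z)\longrightarrow M(S,G).
\]
A character in the kernel extends to a character of $\hG$. By Lemma~\ref{lem:H} the extension vanishes on $H$, which contains $C$. So the homomorphism is injective, and $C/C_0$ is finite by Theorem~\ref{thm:metaplectic}.
\end{proof}

\section{Large powers of simple groups}\label{sec:powers}

Let $T$ be a finite simple group and let $\phi\colon C_0\to T$ be an epimorphism. For $g\in\hG$ we define ${}^g\phi\colon C_0\to T$ by ${}^g\phi(c)=\phi(g^{-1}cg)$. We shall find many independent translates of $\phi$, and a subgroup of small index to which they all extend. For $\Omega\subseteq G(\AS)$ we write $\hOmega=\pi^{-1}(\Omega)$. Note that $\hOmega^j=\pi^{-1}(\Omega^j)$ for $j\ge1$.

\subsection{Extending homomorphisms}

\begin{lem}\label{lem:extend}
Every homomorphism $\phi$ from $C_0$ to a finite group extends to an open subgroup of $\hGamma$ containing $C_0$. Moreover, ${}^g\phi=\phi$ for all $g$ in some open subgroup of $\hGamma$.
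\end{lem}
\begin{proof}
Choose an open normal subgroup $O$ of $\hGamma$ with $O\cap C_0\le\ker\phi$. Then $\phi$ extends to $C_0O$ through $C_0O/O\cong C_0/(O\cap C_0)$. The group $O$ fixes $\phi$, since $[O,C_0]\le O\cap C_0$.
\end{proof}

If $\phi$ extends to $N$, then ${}^g\phi$ extends to $gNg^{-1}$. So to extend many translates at once it suffices to control an intersection of conjugates of $N$, and no information on second cohomology is needed.

\begin{lem}\label{lem:level}
Let $v\notin S$ be a place, corresponding to the maximal ideal $\fp$ of $\cO_S$. Let $\Omega\subseteq G(k_v)$ be a compact set containing $1$, and let $N$ be an open subgroup of $\hGamma$ containing $C_0$. Then there are an open normal subgroup $D$ of $\hGamma$ containing $C_0$ and an integer $f\ge1$ such that
\[
D\cap\hGamma(\fp^{fj})\le gNg^{-1}\qquad\text{for all }j\ge1\text{ and all }g\in\hOmega^j.
\]
\end{lem}
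\begin{proof}
Since $C/C_0$ is finite, there is an open normal subgroup $K$ of $\hGamma$ with $K\le N$ and $K\cap C=C_0$. The compact set $\hOmega$ is covered by finitely many cosets $gK$, so
\[
K'=\bigcap_{g\in\hOmega}gKg^{-1}
\]
is open. It satisfies $C_0\le K'\le K$. Choose $\fa$ with $J(\fa)\le\pi(K')$. Then
\begin{equation}\label{eq:Kprime}
K\cap\hGamma(\fa)\le K\cap K'C=K'(K\cap C)=K'.
\end{equation}

Choose $e\ge1$ such that the matrix entries of all elements of $\Omega\cup\Omega^{-1}$ have valuation at least $-e$. Conjugation by $\omega\in\Omega$ changes only the component at $v$, and $\omega^{-1}y\omega-1=\omega^{-1}(y-1)\omega$. Hence
\[
\omega^{-1}J(\fa\fp^{2e(j+1)})\,\omega\le J(\fa\fp^{2ej})\qquad\text{for all }j\ge0.
\]
Put $N_j=K\cap\hGamma(\fa\fp^{2ej})$ and let $g\in\hOmega$. By \eqref{eq:Kprime} we have $g^{-1}N_{j+1}g\le K$, and together with the last display this gives $g^{-1}N_{j+1}g\le N_j$. By induction, $g^{-1}N_jg\le N_0\le N$ for all $g\in\hOmega^j$.

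Take $D=N_0$ and $f=2e+v(\fa)$. For $j\ge1$ we have $\fa\cap\fp^{fj}\subseteq\fa\fp^{2ej}$, so $D\cap\hGamma(\fp^{fj})\le N_j$.
\end{proof}

\subsection{Independent translates}

\begin{prop}\label{prop:translates}
Let $\phi\colon C_0\to T$ be an epimorphism onto a finite simple group. There are a place $v\notin S\cup\cA$ and a compact set $\Omega\subseteq G(k_v)$, containing $1$, with the following property. For every $j\ge1$ there are $g_1,\dots,g_{2^j}\in\hOmega^j$ such that
\[
({}^{g_1}\phi,\dots,{}^{g_{2^j}}\phi)\colon C_0\longrightarrow T^{2^j}
\]
is surjective.
\end{prop}
\begin{proof}
Stabilisers in a smooth action of $G(\AS)$ are closed. So a point which is not fixed by $\Gis$ is moved by $G(k_v)$ for some $v\notin S\cup\cA$.

\emph{Case 1: $T$ is non-abelian.} Let $M=\ker\phi$ and let $I$ be the set of $\hG$-conjugates of $M$. The action of $\hG$ on $I$ is smooth by Lemma~\ref{lem:extend}, and $C_0$ acts trivially. Hence the $C$-orbits in $I$ are finite, and $G(\AS)$ acts smoothly on the set $I/C$ of these orbits. Let $x\in I/C$ be the orbit of $M$.

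Suppose that $\Gis$ fixes $x$. Then $M$ has finitely many $H$-conjugates, so $H$ normalises $M$ by Lemma~\ref{lem:H}. The resulting map $H\to\Aut(C_0/M)$ has open kernel by Lemma~\ref{lem:extend}, so it is trivial, again by Lemma~\ref{lem:H}. This is impossible, as $C_0\le H$ and $C_0/M$ is non-abelian.

Thus $x$ is moved by some $G(k_v)$ with $v\notin S\cup\cA$. Applying Theorem~\ref{thm:local} to the permutation module $\mathbb Q[I/C]$, we obtain $\Omega$ with $|\Omega^jx|\ge2^j$ for all $j\ge 1$. So there are $2^j$ elements $g\in\hOmega^j$ for which the epimorphisms ${}^g\phi$ have distinct kernels. Since $T$ is non-abelian and simple, their product is surjective.

\emph{Case 2: $T=\F_\ell$ for a prime $\ell$.} Let $E$ be an algebraic closure of $\F_\ell$ and put
\[
V=\Hom(C_0,\F_\ell)\otimes_{\F_\ell}E.
\]
By Lemma~\ref{lem:extend} this is a smooth representation of $\hG/C_0$. We have $V^H=0$, because $\overline{[C_0,H]}=C_0$.

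Let $z$ be the order of the central subgroup $Z=C/C_0$. Choose an eigenvector $y\ne0$ for $Z$ in $E[Z]\phi$, and let $W\le V$ be the corresponding eigenspace. Then $W$ is invariant under $\hG$, and $Z$ acts trivially on $W^{\otimes z}$. So $W^{\otimes z}$ is a smooth representation of $G(\AS)$. Put $x=y^{\otimes z}$.

Suppose that $\Gis$ fixes $x$. Then $H$ preserves the line $Ey$ and acts on it through a finite group of roots of unity. By Lemma~\ref{lem:H} it fixes $y$, contradicting $V^H=0$.

Thus $x$ is moved by some $G(k_v)$ with $v\notin S\cup\cA$. Let $\Omega$ be the $z$-th power of the compact set given by Theorem~\ref{thm:local}. Then
\[
2^{zj}\le\dim\spn(\Omega^jx)\le\bigl(\dim\spn(\hOmega^jy)\bigr)^z.
\]
Since $\hOmega^jC=\hOmega^j$, we have $\spn(\hOmega^jy)\subseteq\spn(\hOmega^j\phi)$. Hence $2^j$ of the homomorphisms ${}^g\phi$ with $g\in\hOmega^j$ are linearly independent over $\F_\ell$, and their product is surjective.
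\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
As $C$ is infinite and $C/C_0$ is finite, the profinite group $C_0$ is non-trivial. So it has an epimorphism $\phi$ onto a finite simple group $T$. If $C$ has an infinite prosoluble quotient, then the image of $C_0$ in that quotient is non-trivial, and we can choose $T$ of prime order.

Extend $\phi$ to an open subgroup $N$ by Lemma~\ref{lem:extend}. Take $v$ and $\Omega$ from Proposition~\ref{prop:translates}, and then $\fp$, $D$ and $f$ from Lemma~\ref{lem:level}. The open subgroup $D_j=D\cap\hGamma(\fp^{fj})$ contains $C_0$, and every ${}^g\phi$ with $g\in\hOmega^j$ extends to a homomorphism $D_j\to T$. By Proposition~\ref{prop:translates} we obtain a homomorphism $D_j\to T^{2^j}$ which is already surjective on $C_0$.

Put $\Delta=\Gamma\cap D$. Then $\Delta\cap\Gamma(\fp^{fj})=\Gamma\cap D_j$ is dense in $D_j$, so it also maps onto $T^{2^j}$.
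\end{proof}

\section{Counting irreducible modules}\label{sec:counting}

The first part of the next lemma is the case of normal subgroups in \cite[Corollary 4.3]{CKV}; for complex representations it already appears in \cite{LM}.

\begin{lem}\label{lem:count}
Let $P$ be a profinite group, let $N$ be an open normal subgroup of index at most $h$, and let $E$ be an algebraically closed field.
\begin{enumerate}[(i)]
\item $R(N,E,n)\le h\,R(P,E,hn)$ for all $n$.
\item Suppose that $N$ maps onto $T^m$, where $T$ is a finite simple group of order $t\ne\operatorname{char}E$. Then
\[
\Bigl(\frac mj\Bigr)^j\le h\,R(P,E,ht^j)\qquad\text{for }1\le j\le m.
\]
\end{enumerate}
\end{lem}
\begin{proof}
(i) An irreducible $N$-module $W$ embeds in every irreducible quotient of $\Ind_N^PW$, and such a quotient has dimension at most $h\dim W$. By Clifford's theorem, an irreducible $P$-module contains at most $h$ isomorphism types of irreducible $N$-modules.

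(ii) Since $t\neq\operatorname{char}E$, the group $T$ has a non-trivial irreducible module $W$ over $E$, of dimension at most $t$. For each set of $j$ coordinates of $T^m$, form the outer tensor product with $W$ in these coordinates and the trivial module in the others. This gives $\binom mj\ge(m/j)^j$ pairwise non-isomorphic irreducible $N$-modules of dimension at most $t^j$. Now apply (i).
\end{proof}

When $C$ is infinite, we take $T$, $\Delta$, $\fp$ and $f$ from Theorem~\ref{thm:powers}, and write $t=|T|$ and $\Delta_j=\Delta\cap\Gamma(\fp^{fj})$. By \eqref{eq:index} there is an integer $A\ge2$ such that
\begin{equation}\label{eq:A}
|\Gamma:\Delta_j|\le A^j\qquad\text{for all }j\ge1.
\end{equation}
The closure of $\Delta_j$ is an open normal subgroup of $\hGamma$ of the same index, and it maps onto $T^{2^j}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $E$ be algebraically closed with $\operatorname{char}E\ne t$. This excludes at most one characteristic, and never excludes characteristic zero. Lemma~\ref{lem:count}(ii), with $h=A^j$ and $m=2^j$, gives
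\[
R\bigl(\hGamma,E,(At)^j\bigr)\ge\Bigl(\frac{2^j}{Aj}\Bigr)^j\ge2^{j^2/2}
\]
for all large $j$. Given $n$, take $j=\lfloor\log n/\log(At)\rfloor$. Since $R(\hGamma,E,n)$ is non-decreasing in $n$, it is at least $n^{c\log n}$ for all large $n$, where $c>0$ depends only on $At$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equivalence}]
The implication (i) $\Rightarrow$ (ii) is the theorem of \cite{LM} and \cite{GR} recalled in the introduction.

(ii) $\Rightarrow$ (iii): Choose $c$ such that $R(\hGamma,\CC,n)\le n^c$ for all $n\ge2$. Suppose that a normal subgroup of index $h\ge2$ maps onto $T^m$, and put $j=\lceil\log_2h\rceil$. If $m\ge j$, then Lemma~\ref{lem:count}(ii) gives
\[
\Bigl(\frac mj\Bigr)^j\le2^j\bigl(2^j|T|^j\bigr)^c.
\]
So in every case $m\le2^{c+1}|T|^c\lceil\log_2h\rceil$.

(iii) $\Rightarrow$ (i): Suppose that $C$ is infinite. The subgroups $\Delta_j$ are proper for large $j$, so (iii) and \eqref{eq:A} give $2^j\le bj\log A$ for all large $j$. This is false.
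\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:soluble}]
By Theorem~\ref{thm:powers} we may assume that $t$ is prime. Then $T^{2^j}$ has at least $2^{2^j}$ complex characters of degree one, and at least $2^{2^j-1}$ subgroups of index $t$. By Lemma~\ref{lem:count}(i) and \eqref{eq:A},
\[
R(\hGamma,\CC,A^j)\ge A^{-j}\,2^{2^j},
\]
and $\Gamma$ has at least $2^{2^j-1}$ subgroups of index at most $tA^j$. Given $n$, take $j$ maximal with $tA^j\le n$. Both assertions follow, for any positive $\varepsilon<\log2/\log A$.
\end{proof}

\begin{rem}
For non-abelian $T$ we obtain no comparable bound on the number of subgroups. Our results therefore do not decide whether subgroup growth characterises the CSP over function fields. Corollary~\ref{cor:soluble} reduces that question to congruence kernels whose prosoluble quotients are all finite.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BT} A.~Borel and J.~Tits, \emph{Groupes r\'eductifs}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{27} (1965), 55--150.

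\bibitem{CKV} G.~Corob Cook, S.~Kionke and M.~Vannacci, \emph{Counting irreducible modules for profinite groups}, arXiv version of October 2021.

\bibitem{GR} J.~Garc\'ia-Rodr\'iguez, \emph{Representation growth}, PhD thesis, Universidad Aut\'onoma de Madrid, 2016.

\bibitem{Lu} A.~Lubotzky, \emph{Subgroup growth and congruence subgroups}, Invent. Math. \textbf{119} (1995), 267--295.

\bibitem{LM} A.~Lubotzky and B.~Martin, \emph{Polynomial representation growth and the congruence subgroup problem}, Israel J. Math. \textbf{144} (2004), 293--316.

\bibitem{LS} A.~Lubotzky and D.~Segal, \emph{Subgroup growth}, Progress in Mathematics 212, Birkh\"auser, Basel, 2003.

\bibitem{Ma} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, Berlin, 1991.

\bibitem{OAI} OpenAI, \emph{The Margulis--Platonov conjecture over global function fields}, preprint, October 2026, \texttt{github.com/openai/math}.

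\bibitem{Pa} V.~Pa\v{s}k\=unas, \emph{On the restriction of representations of $\GL_2(F)$ to a Borel subgroup}, Compos. Math. \textbf{143} (2007), 1533--1544.

\bibitem{PlR} V.~P.~Platonov and A.~S.~Rapinchuk, \emph{Abstract properties of $S$-arithmetic groups and the congruence problem}, Russian Acad. Sci. Izv. Math. \textbf{40} (1993), 455--476.

\bibitem{Pr} G.~Prasad, \emph{Strong approximation for semi-simple groups over function fields}, Ann. of Math. (2) \textbf{105} (1977), 553--572.

\bibitem{PR96} G.~Prasad and A.~S.~Rapinchuk, \emph{Computation of the metaplectic kernel}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{84} (1996), 91--187.

\bibitem{PR10} G.~Prasad and A.~S.~Rapinchuk, \emph{Developments on the congruence subgroup problem after the work of Milnor, Bass and Serre}, in: Collected papers of John Milnor, V: Algebra, Amer. Math. Soc., Providence, 2010, 307--325.

\end{thebibliography}

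\end{document}
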